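# The fractional Yamabe problem of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ndiaye, Sire and Sun solved the fractional Yamabe problem on conformal infinities of Poincaré–Einstein manifolds for γ<2, under positivity assumptions. They conjectured that it is solvable for every γ∈(0,n/2) when the fractional GJMS operator satisfies the strong maximum principle. We prove this conjecture, assuming only the weak maximum principle. We also extend their theorem for general asymptotically hyperbolic metrics. For 1<γ<2 and positive Yamabe type, we give a necessary and sufficient condition for the existence of a metric of constant positive fractional curvature.

## 1. Introduction

Let $(X^{n+1},g_+)$, $n\ge2$, be asymptotically hyperbolic with conformal infinity $(M,[h])$. As in [NSS], conformal compactifications are assumed smooth. Each representative $h$ determines a collar on which $g_+=\rho^{-2}(d\rho^2+h_\rho)$ and $h_0=h$.

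We call $g_+$ *asymptotically Einstein* if $|\mathrm{Ric}+ng_+|_{g_+}=O(\rho^n)$. This includes Poincaré–Einstein metrics. The Taylor coefficient of $h_\rho$ of order $l<n$ then vanishes for odd $l$, and for even $l$ it is a natural tensor involving $l$ derivatives of $h$ [FG].

Fix $\gamma\in(0,n/2)$ and put
$$\lambda=n-2\gamma,\quad p=\frac{n+2\gamma}{n-2\gamma},\quad q=\frac{p+1}{p},\quad r=\frac n{2\gamma}=\frac{p+1}{p-1},\quad s=\frac n2+\gamma .$$
We consider the operator $P=P_h^\gamma$ in three settings.

- **(I)** $\gamma\in\mathbb N$, and $P$ is the GJMS operator of any closed manifold $(M,h)$.
- **(E)** $\gamma\notin\mathbb N$, and $g_+$ is asymptotically Einstein.
- **(H)** $2\gamma\notin\mathbb N$, and $g_+$ is any asymptotically hyperbolic metric.

In (E) and (H) we assume that $s(n-s)$ is not an $L^2$ eigenvalue of $-\Delta_{g_+}$, so that $P$ is defined. For $f\in C^\infty(M)$ there is then a unique solution of $-\Delta_{g_+}v=s(n-s)v$ of the form $v=\rho^{\lambda/2}w$ with $w\in C^\infty(\overline X)+\rho^{2\gamma}C^\infty(\overline X)$ and $w|_M=f$. One sets
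$$Pf=d_\gamma[w],\qquad d_\gamma=4^\gamma\,\Gamma(\gamma)/\Gamma(-\gamma),$$
where $[w]$ is the coefficient of $\rho^{2\gamma}$ in $w$.

In all three settings $P$ is a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|_h^{2\gamma}$ [JS, GZ]. For $\hat h=u^{4/\lambda}h$ it satisfies $P_{\hat h}f=u^{-p}P_h(uf)$. The fractional curvature is $Q_h^\gamma=P_h(1)$. The fractional Yamabe problem asks for a conformal metric with constant $Q^\gamma$, that is, for a smooth $u>0$ with $Pu=cu^p$.

### Previous results

- For $0<\gamma<1$, the Poincaré–Einstein case was completed by Ndiaye, Sire and Sun [NSS], after [GQ, GW, KMW, MN2]. They also treated asymptotically hyperbolic metrics with vanishing mean curvature when $n<2\gamma+2$.
- For $1<\gamma<2$, [NSS] solves the problem for Poincaré–Einstein metrics when a single representative has both scalar curvature $R\ge0$ and $Q^\gamma\ge0$, $Q^\gamma\not\equiv0$. These conditions imply the strong maximum principle [CC]. Sharp comparisons of fractional Yamabe constants for $\gamma<2$ are proved in [WZ, Z].
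- For integer $\gamma$, Mazumdar–Vétois [MV] and Mazumdar–Ndiaye [MaN] solve the problem when the Yamabe constant of order $2\gamma$ and the Green function are positive. For $\gamma=2$ see also [GM, HY1, HY2, Li].
- For non-integer $\gamma>2$, the only general existence theorem I know is that of Qing and Raske [QR]. It concerns locally conformally flat manifolds with small Poincaré exponent.

The introduction of [NSS] conjectures existence for all $\gamma\in(0,n/2)$, provided $P$ satisfies the strong maximum principle.

### New results

We need only the weak maximum principle:
$$u\in C^\infty(M),\quad Pu\ge0\quad\Longrightarrow\quad u\ge0. \tag{MP}$$

**Theorem 1.** *Let $0<\gamma<n/2$, in setting (E) or (I). If (MP) holds, then $[h]$ contains a smooth metric of constant positive $Q^\gamma$-curvature.*

This proves the conjecture. It assumes no coercivity of $P$, no strict positivity of the Green function, no lower bound on the spectrum of $-\Delta_{g_+}$, and no positive mass theorem. We do not claim that the solution is a minimizer.

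**Theorem 2.** *The same conclusion holds in setting (H), under (MP), if $n<2\gamma+2$. It also holds if $n<2\gamma+4$ and the mean curvature vanishes, that is, $\operatorname{tr}_h\partial_\rho h_\rho|_{\rho=0}\equiv0$.*

**Theorem 3.** *Let $g_+$ be Poincaré–Einstein, let $(M,[h])$ have positive Yamabe constant, and let $1<\gamma<\min\{2,n/2\}$. Exactly one of the following holds.*

1. *$P$ satisfies (MP), and $[h]$ contains a metric of constant positive $Q^\gamma$.*
2. *$[h]$ contains a metric with $Q^\gamma\equiv0$.*
3. *$[h]$ contains a metric with $Q^\gamma\le0$, $Q^\gamma\not\equiv0$.*

*The first alternative holds if and only if some conformal metric has $Q^\gamma\ge0$, $Q^\gamma\not\equiv0$. It also holds whenever $\int uPu>0$ for all smooth $u>0$, in particular when the fractional Yamabe constant is positive.*

The proofs use the integral equation for $P^{-1}$, as Hang and Yang [HY2] did for $\gamma=2$. Section 2 carries out the topological argument of Bahri and Coron [BC] for a general nonnegative kernel. Sections 3 and 4 prove an inequality of Aubin's type for every real order.

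We take $M$ connected; see the remark in Section 5 for the general case. The letters $c,C$ denote positive constants that may change from line to line.

## 2. An existence theorem for integral equations

On $\mathbb R^n$ put $K_0f=|x|^{-\lambda}*f$. Let
$$U_\varepsilon(x)=c_{n,\gamma}\Big(\frac{\varepsilon}{\varepsilon^2+|x|^2}\Big)^{\lambda/2},\qquad S=\int U_\varepsilon^{p+1},$$
with the constant chosen so that $K_0(U_\varepsilon^p)=U_\varepsilon$. By [CLO] (see also [YL]), every nonzero nonnegative solution $v\in L^{p+1}(\mathbb R^n)$ of $v=K_0(v^p)$ is a translate of some $U_\varepsilon$.

Call a kernel $K(x,y)$ on $M$ *admissible* if it is symmetric, nonnegative, continuous off the diagonal, and satisfies $d(x,y)^\lambda K(x,y)\to1$ uniformly as $d(x,y)\to0$. By the Hardy–Littlewood–Sobolev (HLS) inequality, $K:L^q\to L^{p+1}$ is bounded. Denote its norm by $\Lambda$.

For nonzero $f\ge0$ in $L^q$ define
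$$V_f=\frac f{Kf},\qquad \mu_f=V_f^r\,dv,\qquad A(f)=\mu_f(M),$$
with $V_f=0$ where $f=0$.

**Proposition 4.** *Let $K$ be admissible. The equation $u=K(u^p)$ has a positive continuous solution in each of the following cases.*

*(a) $A(f)<S$ for some $f$.*

*(b) There is a continuous family of nonnegative $f_{a,\varepsilon}\in L^q$, $(a,\varepsilon)\in M\times(0,\varepsilon_0]$, with the following properties, uniformly in $a$.*

- *(b1) As $\varepsilon\to0$, $A(f_{a,\varepsilon})\le S+o(\varepsilon^{\lambda/2})$ and $\mu_{f_{a,\varepsilon}}-S\delta_a\rightharpoonup0$.*
- *(b2) We have $\mu_{f_{a,\varepsilon}}(B(a,\varepsilon))\ge c$. Also $Kf_{a,\varepsilon}\le C\varepsilon^{-\lambda/2}$ on $B(a,\varepsilon)$, and $Kf_{a,\varepsilon}\ge c\varepsilon^{\lambda/2}$ on $B(a,\delta_0)$ for a fixed $\delta_0>0$.*

The error allowed in (b1) is much larger than the mass term $\varepsilon^\lambda$. For $\gamma=1$ this corresponds to the theorem of Bahri and Brezis in dimensions $n\le5$ [BB].

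### Step 1. Regularity

It suffices to find a nonzero solution $0\le u\in L^{p+1}$. Indeed, write
$$u=K(bu)+K(u^p1_{u\le L}),\qquad b=u^{p-1}1_{u>L}.$$
The last term is bounded. For $n/\lambda<t<\infty$, HLS gives $\|K(bw)\|_t\le C_t\|b\|_r\|w\|_t$. For large $L$, the map $w\mapsto K(bw)$ is therefore a contraction on both $L^{p+1}$ and $L^t$. Hence $u\in L^t$ for all finite $t$, and $u$ is continuous. Since $K>0$ near the diagonal and $M$ is connected, $u>0$.

Assume from now on that no such solution exists.

### Step 2. Quantization

Put $N(t)=t_+^p$. We claim the following version of Struwe's decomposition.

*If $u_j$ is bounded in $L^{p+1}$ and $u_j-KN(u_j)\to0$ in $L^{p+1}$, then along a subsequence $|u_j|^{p+1}dv\rightharpoonup S\sum_{i=1}^k\delta_{y_i}$. Here $k\ge0$, and the points $y_i$ need not be distinct.*

We pass to subsequences freely. Since $K:L^q\to L^1$ is compact, $u_j$ converges almost everywhere to a solution of $u=KN(u)$, which must be zero. Thus $f_j=N(u_j)$ tends to zero weakly in $L^q$, and $\int f_j\to0$.

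Suppose $\|u_j\|_{p+1}\ge c$. Put $\|f\|_*=\sup_{x,t}t^{-\lambda/2}\int_{B(x,t)}f$, and let $\mathfrak M$ be the maximal operator. Hedberg's dyadic decomposition gives
$$Kf\le C\big(t^{2\gamma}\mathfrak Mf+t^{-\lambda/2}\|f\|_*\big)\qquad\text{for all }t>0.$$
Optimizing in $t$ pointwise and integrating gives $\|Kf\|_{p+1}\le C\|f\|_q^{1/p}\|f\|_*^{1-1/p}$. Hence there are $x_j\to y_1$ and $t_j$ with
$$t_j^{-\lambda/2}\int_{B(x_j,t_j)}f_j\ge c.$$
Necessarily $t_j\to0$.

Set $v_j(z)=t_j^{\lambda/2}u_j(\exp_{x_j}t_jz)$ for $|z|<\delta/t_j$, with $\delta$ small and fixed. The rescaled kernels converge to $|z-z'|^{-\lambda}$ and are dominated by a multiple of it. By Hölder's inequality, the complement of $B(x_j,Lt_j)$ contributes $O(L^{-\lambda/2})$ to the rescaled $Kf_j$ on $|z|<L/2$.

Local compactness now shows that $v_j\to v$ almost everywhere, where $v\in L^{p+1}$, $v=K_0N(v)$ and $\int_{B_1}N(v)\ge c$. So $v$ is a translate of some $U_\varepsilon$.

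Let $w_j=t_j^{-\lambda/2}v(t_j^{-1}\exp_{x_j}^{-1}(\cdot))$ on $B(x_j,\delta)$, extended by zero. Then $w_j-KN(w_j)\to0$ in $L^{p+1}$. Inside the ball this is dominated convergence after rescaling. Outside it, use that $N(w_j)\to0$ in $L^1(M)$ and in $L^q(M\setminus B(x_j,\delta/2))$.

The Brezis–Lieb argument, in the rescaled variables, gives
$$\big\||u_j|^{p+1}-|u_j-w_j|^{p+1}-w_j^{p+1}\big\|_1\to0,\qquad \|N(u_j)-N(u_j-w_j)-N(w_j)\|_q\to0 .$$
Thus $u_j-w_j$ satisfies the hypotheses of the claim, and its limiting measure is smaller by $S\delta_{y_1}$. The procedure stops after finitely many steps, which proves the claim.

### Step 3. Deformation

On $\mathcal C=\{f\ge0:0<\|f\|_q\le1\}$ define
$$I(f)=\int fKf>0,\qquad E=I^{-r},\qquad f^*=\frac{(Kf)^p}{\|Kf\|_{p+1}^p},\qquad D(f)=\|Kf\|_{p+1}-I(f).$$
Then $\|f^*\|_q=1$ and $0\le D\le\Lambda$. We use the conditional gradient step
$$\Phi_t(f)=f+\frac{tD(f)}{4\Lambda}(f^*-f),\quad 0\le t\le1,\qquad \Phi=\Phi_1 .$$
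This is a continuous homotopy of $\mathcal C$. Since $I(f+\theta(f^*-f))\ge I(f)+2\theta D(f)-4\Lambda\theta^2$, we have
$$I(\Phi_tf)\ge I(f)+tD(f)^2/(4\Lambda). \tag{1}$$

Suppose $D(f_j)\to0$ and $I(f_j)\to b>0$. Uniform convexity of $L^q$ gives $f_j-f_j^*\to0$. Step 2 then applies to $u_j=b^{-p/(p-1)}Kf_j$, and $\int u_j^{p+1}\to b^{-r}$. Hence, along a subsequence and for some $k\ge1$,
$$E(f_j)\to kS,\qquad f_j^q\,dv\rightharpoonup\frac1k\sum_{i=1}^k\delta_{y_i}. \tag{2}$$

Put $\mathcal W_k=\{E<(k+1)S\}$. By (1), $D$ tends to zero along every orbit of $\Phi$, so (2) forces $\mathcal W_0=\emptyset$. On the other hand, Hölder's inequality gives
$$\int f^q=\int(fKf)^{q/2}V_f^{q/2}\le I(f)^{q/2}A(f)^{1-q/2},\quad\text{that is,}\quad E(f/\|f\|_q)\le A(f). \tag{3}$$
This proves (a).

Now let $kS<b\le(k+1)S$. By (2), $D$ is bounded away from zero on $\{b\le E\le b'\}$ for each $b'<(k+1)S$. By (1), an iterate of $\Phi$ carries any compact subset of $\mathcal W_k$ into $\{E<b\}$. Since $\Phi_t$ preserves all sublevel sets, inclusion induces an isomorphism
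$$H_*(\{E<b\},\mathcal W_{k-1})\cong H_*(\mathcal W_k,\mathcal W_{k-1}). \tag{4}$$
All homology and cohomology is singular, with $\mathbb Z_2$ coefficients.

### Step 4. Sums of bubbles

Assume (b). Let $B_k$ be the space of probability measures on $M$ supported on at most $k$ points, with $B_0=\emptyset$. Write $\sigma\in B_k$ as $\sum_{i=1}^k\alpha_i\delta_{a_i}$ with all $\alpha_i>0$, repeating points if necessary. Put
$$f_i=f_{a_i,\varepsilon},\qquad f=\sum\alpha_if_i,\qquad F_\varepsilon(\sigma)=f/\|f\|_q .$$
The map $F_\varepsilon(\sigma)$ is continuous in $(\varepsilon,\sigma)$.

With $\theta_i=\alpha_iKf_i/Kf$ we have $\sum\theta_i=1$ and $V_f=\sum\theta_iV_{f_i}$ wherever $Kf>0$. By convexity,
$$\mu_f\le\sum_i\theta_i\mu_{f_i}\le\sum_i\mu_{f_i}. \tag{5}$$
Choose $0\le e(\varepsilon)=o(\varepsilon^{\lambda/2})$ with $A(f_{a,\varepsilon})\le S+e(\varepsilon)$. Then (3) and (5) give
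$$E(F_\varepsilon\sigma)\le k(S+e(\varepsilon)). \tag{6}$$

Cover $M$ by $N_0$ sets of diameter less than $\delta_0/2$. Let $\varepsilon<\delta_0/2$, $k\ge2N_0$ and $m=\lfloor k/2N_0\rfloor$. One of the sets contains $2m$ of the points $a_i$. Each of the $m$ lightest of these has $m$ others of at least the same weight. For such an index $i$, (b2) gives
$$(1-\theta_i)/\theta_i\ge cm\varepsilon^\lambda\qquad\text{on }B(a_i,\varepsilon).$$
The first inequality in (5) therefore yields
$$E(F_\varepsilon\sigma)\le kS+ke(\varepsilon)-ck\min\{1,k\varepsilon^\lambda\},$$
with $c$ independent of $k$ and $\varepsilon$.

If $k\varepsilon^\lambda\le1$, the excess over $kS$ is at most $e(\varepsilon)^2/(4c\varepsilon^\lambda)=o(1)$. If $k\varepsilon^\lambda\ge1$, the excess is negative for small $\varepsilon$. For $k<2N_0$ we use (6). After decreasing $\varepsilon_0$ we conclude that
$$F_\varepsilon(B_k)\subset\mathcal W_k\ \text{ for all }k\text{ and }\varepsilon\le\varepsilon_0,\qquad F_{\varepsilon_0}(B_k)\subset\mathcal W_{k-1}\ \text{ for large }k. \tag{7}$$

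We also need the case of near equality. Fix $k$, and take any sequence of pairs $(\varepsilon,\sigma)$ with $\varepsilon\to0$ and $E(F_\varepsilon\sigma)\ge kS$. Then
$$(F_\varepsilon\sigma)^q\,dv-\frac1k\sum_i\delta_{a_i}\rightharpoonup0. \tag{8}$$
Indeed, (3) and (5) force $A(f)\to kS$. So $\sum\mu_{f_i}-\mu_f\to0$ in total variation, and $\mu_f-S\sum\delta_{a_i}\rightharpoonup0$.

Moreover, equality holds asymptotically in (3). The probability densities $g_1=fKf/I(f)$ and $g_2=V_f^r/A(f)$ thus satisfy $\int g_1^{q/2}g_2^{1-q/2}\to1$. The inequality
$$\tfrac q2g_1+(1-\tfrac q2)g_2-g_1^{q/2}g_2^{1-q/2}\ge c(\sqrt{g_1}-\sqrt{g_2})^2$$
then shows that $g_1^{q/2}g_2^{1-q/2}-g_2\to0$ in $L^1$. Since $g_1^{q/2}g_2^{1-q/2}$ is a constant multiple of $f^q$, (8) follows.

### Step 5. Topology

Identify the symmetric product $\Sigma_k=M^k/\mathfrak S_k$ with the set of measures $\frac1k\sum\delta_{a_i}$. Let $\pi:B_k\setminus B_{k-1}\to\Sigma_k$ replace all weights by $1/k$.

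The subspace $B_{k-1}$ is a deformation retract of arbitrarily small open neighbourhoods in $B_k$. By excision, cap product with classes pulled back by $\pi$ makes $H_*(B_k,B_{k-1})$ an $H^*(\Sigma_k)$-module. We use the following purely topological fact of Bahri and Coron [BC]; see also [MN1] and [NSS, Section 6].

> There are classes $[B_k]\in H_{(n+1)k-1}(B_k,B_{k-1})$ and $O_k\in H^n(\Sigma_k)$ such that $[B_1]=[M]$ and $\partial(O_k\frown[B_k])=[B_{k-1}]$ for $k\ge2$. Here $\partial$ is the boundary map of the triple $(B_k,B_{k-1},B_{k-2})$.

By (7), the classes
$$z_k=(F_\varepsilon)_*[B_k]\in H_*(\mathcal W_k,\mathcal W_{k-1})$$
are defined, do not depend on $\varepsilon$, and vanish for large $k$. Let $k\ge1$ be the least index with $z_k=0$.

Metrize weak convergence of nonnegative measures of mass at most one by the bounded-Lipschitz norm. The compact polyhedron $\Sigma_k$ is an absolute neighbourhood retract. So some open $\eta$-neighbourhood $\mathcal N$ of it admits a retraction $\varrho:\mathcal N\to\Sigma_k$. Put
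$$\mathcal V=\{f\in\mathcal W_k:f^qdv\in\mathcal N\},\qquad \mathcal Y=\mathcal V\cup\mathcal W_{k-1}.$$
Both $\mathcal V$ and $\mathcal W_{k-1}$ are open. Excision and the map $f\mapsto\varrho(f^qdv)$ make $H_*(\mathcal Y,\mathcal W_{k-1})$ an $H^*(\Sigma_k)$-module.

For $b>kS$ close to $kS$ we have $\Phi(\{E<b\})\subset\mathcal Y$. Otherwise there are $f_j$ with $kS\le E(\Phi f_j)\le E(f_j)\to kS$ and $\Phi f_j\notin\mathcal V$. Then (1) gives $D(f_j)\to0$ and $\Phi f_j-f_j\to0$, which contradicts (2).

Fix such a $b$. By (6), $F_\varepsilon(B_k)\subset\{E<b\}$ for small $\varepsilon$. By (4) and $z_k=0$, the map $\widetilde F=\Phi\circ F_\varepsilon$ satisfies
$$\widetilde F_*[B_k]=0\quad\text{in }H_*(\mathcal Y,\mathcal W_{k-1}). \tag{9}$$

Let $\Omega$ be the open set of $\sigma\in B_k\setminus B_{k-1}$ for which $(\widetilde F\sigma)^qdv$ is at distance less than $\eta$ from $\pi(\sigma)$. For small $\varepsilon$,
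$$B_k=\Omega\cup\widetilde F^{-1}(\mathcal W_{k-1}).$$
To see this, take a sequence with $\varepsilon\to0$ and $E(\widetilde F\sigma)\ge kS$. By (7), $\sigma\notin B_{k-1}$. By (1) and (6), $\widetilde F\sigma-F_\varepsilon\sigma\to0$. Now (8) shows that eventually $\sigma\in\Omega$.

On $\Omega$, the map $\sigma\mapsto\varrho((\widetilde F\sigma)^qdv)$ is homotopic to $\pi$: apply $\varrho$ to the segment joining the two measures.

If $k=1$, then $\Omega=M$, $\mathcal Y=\mathcal V$, and $\widetilde F$ has a left homotopy inverse. This contradicts (9).

If $k\ge2$, excision to $\Omega$ and naturality of the cap product show that
$$\widetilde F_*:H_*(B_k,B_{k-1})\to H_*(\mathcal Y,\mathcal W_{k-1})$$
is $H^*(\Sigma_k)$-linear. Since $\Phi_t$ preserves sublevel sets,
$$z_{k-1}=\widetilde F_*\,\partial(O_k\frown[B_k])=\partial\big(O_k\frown\widetilde F_*[B_k]\big)=0 .$$
This contradicts the choice of $k$ and proves Proposition 4. ∎

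## 3. The symbol of $P$

In a chart, give $\partial_x^\alpha\partial_\rho^l(h_\rho)_{ab}|_{\rho=0}$ the weight $|\alpha|+l$. Call a quantity *universal of weight $j$* if it is a weighted homogeneous polynomial of degree $j$ in the derivatives of positive weight. Its coefficients may depend only on $n$, $\gamma$, the matrix $h_{ab}(x)$, and auxiliary variables such as $\xi$. In setting (I) only $l=0$ occurs.

Locality of the symbol goes back to [JS]. We prove the form we need, including half-integer orders.

**Lemma 5.** *The full symbols of $P$ and of its parametrices are $\sum\sigma_j^+$ and $\sum\sigma_j^-$. Here $\sigma_j^\pm(x,\xi)$ is universal of weight $j$ and homogeneous of degree $\pm2\gamma-j$ in $\xi$.*

*On a closed Ricci-flat manifold, the operator $(-\Delta_h)^{-\gamma}$, defined as zero on constants, has the symbol $\sum\sigma_j^-$ that corresponds to $h_\rho\equiv h$.*

**Proof.** The composition formula reduces the statement about $\sigma^-_j$ to the one about $\sigma_j^+$. In setting (I), $P$ is a natural differential operator, homogeneous under scaling of $h$. It equals $(-\Delta_h)^\gamma$ for Ricci-flat $h$ [FG]. So assume $\gamma\notin\mathbb N$.

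Conjugate $-\Delta_{g_+}-s(n-s)$ by $\rho^{\lambda/2}$. In the collar the resulting operator is
$$\mathcal L=-\rho\partial_\rho(\rho\partial_\rho-2\gamma)-\rho\kappa\,(\rho\partial_\rho+\tfrac\lambda2)-\rho^2\Delta_{h_\rho},\qquad \kappa=\partial_\rho\log\sqrt{\det h_\rho}. \tag{10}$$

If $2\gamma\notin\mathbb N$, let $\mathcal A=C^\infty(\overline X)+\rho^{2\gamma}C^\infty(\overline X)$. If $2\gamma$ is odd, let $\mathcal A$ consist of the smooth functions with no odd Taylor terms in $\rho$ of order below $2\gamma$. These are Fréchet spaces. Put
$$\mathcal A_0=\{w\in\mathcal A:w|_M=0,\ [w]=0\}.$$
Then $\mathcal L\mathcal A\subset\mathcal A_0$. For odd $2\gamma$ this uses that $h_\rho$ is even modulo $\rho^n$ and that $2\gamma<n$.

The map $w\mapsto(\mathcal Lw,w|_M)$ is a bijection $\mathcal A\to\mathcal A_0\times C^\infty(M)$. Injectivity is the spectral assumption. For surjectivity, first solve in formal series, noting that the only indicial roots are $0$ and $2\gamma$. Then sum the series by Borel's lemma and remove the error with the resolvent, which maps functions vanishing to infinite order into $\rho^sC^\infty(\overline X)$ [MM, GZ].

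By the open mapping theorem, for each $l$ there is an $m$ with
$$\|P(w|_M)-d_\gamma[w]\|_{C^l}\le C\|\mathcal Lw\|_{(m)}\qquad(w\in\mathcal A). \tag{11}$$
Here $\|g\|_{(m)}$ is the infimum of $\|g_1\|_{C^m}+\|g_2\|_{C^m}$ over decompositions $g=g_1+\rho^{2\gamma}g_2$.

In a chart, Taylor expansion in $\rho$ gives $e^{-ix\cdot\xi}\mathcal Le^{ix\cdot\xi}\sim\sum_{i\ge0}\mathcal L_i$. The operator $\mathcal L_i$ has degree $-i$ under $(\rho,\xi)\mapsto(\rho/t,t\xi)$. It has weight $i$ if each $\partial_x$ is given weight one. The leading term is
$$\mathcal L_0=-\rho\partial_\rho(\rho\partial_\rho-2\gamma)+\rho^2|\xi|_h^2 .$$

Let $\mathcal A^1$ and $\mathcal A_0^1$ be the analogues of $\mathcal A$ and $\mathcal A_0$ on $[0,\infty)$, with rapid decay of all derivatives at infinity. For $g\in\mathcal A_0^1$, the problem
$$(-t\partial_t(t\partial_t-2\gamma)+t^2)\beta=g,\qquad \beta(0)=0,$$
has a unique solution in $\mathcal A^1$. This follows from formal series and variation of constants with the Bessel solutions $t^\gamma I_\gamma$ and $t^\gamma K_\gamma$. The decaying homogeneous solution $\beta_0=2^{1-\gamma}\Gamma(\gamma)^{-1}t^\gamma K_\gamma(t)$ has $\beta_0(0)=1$ and $d_\gamma[\beta_0]=1$.

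Take a cutoff $\chi(x)$, set $b_0=\chi\beta_0(\rho|\xi|_h)$, and solve recursively
$$\mathcal L_0b_j=-\sum_{i=1}^j\mathcal L_ib_{j-i},\qquad b_j|_{\rho=0}=0 .$$
Each term of $\mathcal L_i$ with $i\ge1$ is $\rho^l$ times an operator in $\rho\partial_\rho$ and $\partial_x$, where $l\ge1$. When $2\gamma$ is odd, $l$ is even or at least $n$. So every term on the right lies in $\mathcal A_0^1$.

By induction, $b_j$ is a finite sum of terms $c(x,\xi)\beta(\rho|\xi|_h)$. Here $\beta\in\mathcal A^1$ depends only on $n$ and $\gamma$, and $c$ is homogeneous of degree $-j$. Where $\chi\equiv1$, the coefficient $c$ is universal of weight $j$.

Let $\zeta(\rho)$ be a cutoff equal to one near zero, and put $w=e^{ix\cdot\xi}\zeta\sum_{j\le N}b_j$. Up to a rapidly decreasing error, $e^{-ix\cdot\xi}\mathcal Lw$ is a finite sum of terms of the above form, of degree at most $-N-1$, multiplied by smooth functions. Hence
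$$\|\mathcal Lw\|_{(m)}=O(|\xi|^{m+2\gamma-N-1}).$$
Since $N$ is arbitrary, (11) gives $e^{-ix\cdot\xi}P(\chi e^{ix\cdot\xi})\sim d_\gamma\sum[b_j]$. Thus $\sigma_j^+=d_\gamma[b_j]$ where $\chi\equiv1$, which proves the first statement.

Now let $h$ be Ricci-flat. Mollify $e^{n|t|/2}$ and normalize, to get a smooth $\psi>0$ with $\psi=e^{n|t|/2}$ for $|t|\ge1$ and $\psi''\ge\frac{n^2}4\psi$. The metric $dt^2+\psi^{4/n}h$ on $\mathbb R\times M$ has two Einstein ends with $h_\rho\equiv h$. Its spectrum lies in $[n^2/4,\infty)$, because
$$\int v_t^2\psi^2dt=\int\big((\psi v)_t^2+\psi\psi''v^2\big)dt .$$
So (11) is available on this manifold.

Let $-\Delta_h\varphi=\nu\varphi$ with $\|\varphi\|_2=1$, and apply (11) to $w=\zeta(\rho)\beta_0(\rho\sqrt\nu)\varphi$ on one end. This gives $P\varphi-\nu^\gamma\varphi=O(\nu^{-\infty})$ in every $C^l$. So $P-(-\Delta_h)^\gamma$ is smoothing, and $(-\Delta_h)^{-\gamma}$ is a parametrix of $P$. ∎

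## 4. The energy of one bubble

In this section $K$ is any real parametrix of $P$, multiplied by the positive constant that makes its kernel asymptotic to $d(x,y)^{-\lambda}$. Fix $a\in M$, normal coordinates $x$ at $a$, and a small $\delta>0$. Put
$$f=U_\varepsilon^p\,1_{|x|<\delta},\qquad \ell=(\varepsilon^2+|x|^2)^{1/2}.$$

For $0\le t<n$ we have
$$\int_{\mathbb R^n}|x-y|^{-\lambda}(\varepsilon+|x|+|y|)^t\,U_\varepsilon^p(y)\,dy\le C\ell^tU_\varepsilon(x). \tag{12}$$
On $|y|\le2\ell$ this follows from $K_0(U_\varepsilon^p)=U_\varepsilon$. The remaining region contributes at most $C\varepsilon^{n-\lambda/2}\ell^{t-n}\le C\ell^tU_\varepsilon(x)$.

On the ball $|x|<\delta$ the kernel is comparable to $|x-y|^{-\lambda}$. Using the region $|y|<\varepsilon$ for the lower bound, we get
$$cU_\varepsilon\le Kf\le CU_\varepsilon\qquad(|x|<\delta). \tag{13}$$
In particular $A(f)=\int_{|x|<\delta}(f/Kf)^r\,dv$ is defined.

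**Lemma 6.** *For every non-integer $\tau\in(0,\lambda)$,*
$$A(f)=S+\sum_{1\le j<\tau}A_j(a)\varepsilon^j+O(\varepsilon^\tau),$$
*where $A_j$ is a universal scalar invariant of weight $j$. The estimate is uniform in $a$. It is also uniform over compact smooth families of conformal metrics, when $K$ is transformed by conformal covariance.*

**Proof.** For $j<\lambda$ the symbol $\sigma_j^-$ is locally integrable in $\xi$. Its inverse Fourier transform is smooth away from zero and homogeneous of degree $j-\lambda$. A symbol of order $-2\gamma-\tau>-n$ has kernel $O(|x-y|^{\tau-\lambda})$ [St, Chapter VI].

Taylor expand the symbols at $x=0$. The kernel of $K$ with respect to $dy$ becomes
$$|x-y|^{-\lambda}+\sum_{1\le j<\tau}\mathcal K_j(x,y)+O\big(|x-y|^{-\lambda}(|x|+|y|)^\tau\big). \tag{14}$$
Each $\mathcal K_j$ is universal of weight $j$ in the jets at $a$. It is homogeneous of degree $j-\lambda$ in $(x,y)$ and bounded by $C|x-y|^{-\lambda}(|x|+|y|)^j$.

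Put $\psi_j=U_\varepsilon^{-1}\int_{\mathbb R^n}\mathcal K_j(\cdot,y)U_\varepsilon^p(y)\,dy$. This function is homogeneous of degree $j$ in $(x,\varepsilon)$, and it is $O(\ell^j)$ by (12). Applying (12) with $t=\tau$, both to the remainder in (14) and to the region $|y|>\delta$, gives
$$Kf=U_\varepsilon\Big(1+\sum_{1\le j<\tau}\psi_j+O(\ell^\tau)\Big)\qquad(|x|<\delta).$$

By (13), we may apply Taylor's formula in
$$A(f)=\int_{|x|<\delta}U_\varepsilon^{p+1}(Kf/U_\varepsilon)^{-r}\sqrt{\det h}\,dx .$$
Since $\int_{\mathbb R^n}U_\varepsilon^{p+1}\ell^t=C_t\varepsilon^t$ for $t<n$, the expansion follows, with $A_j$ universal of weight $j$.

The number $A(f)$ does not depend on the orthonormal frame at $a$, so neither does $A_j$. All constants depend on finitely many seminorms of the metric and of $K$, which gives the uniformity. ∎

By Weyl's theorem on $O(n)$-invariants, $A_j$ is a linear combination of complete contractions of weight $j$. Hence $A_1$ is a constant multiple of $\operatorname{tr}_h\partial_\rho h_\rho|_{\rho=0}$. In settings (E) and (I), the $A_j$ with $j<\lambda$ are Riemannian invariants of $h$ alone. Whenever they are defined, they have the form
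$$A_1=A_3=0,\qquad A_2=c_0R,\qquad A_4=c_1\Delta R+c_2R^2+c_3|\mathrm{Ric}|^2+c_4|W|^2. \tag{15}$$
Here $W$ is the Weyl tensor, and the real constants $c_i$ depend only on $n$ and $\gamma$.

**Lemma 7.** *If $\lambda>4$, then $c_4<0$.*

**Proof.** Here $n\ge5$. Since $c_4$ is universal, it suffices to show that $A_4(a)<0$ at one non-flat point of one closed Ricci-flat manifold, for example $K3\times T^{n-4}$. By Lemma 5 we may take $K=c(-\Delta_h)^{-\gamma}$. Fix $4<\tau<\min\{5,\lambda\}$.

Let
$$\Theta(x)=\sum_{i,j}\big(R_{ikjl}(a)x^kx^l\big)^2.$$
This is a nonnegative, nonzero quartic form. Ricci-flatness gives $\sqrt{\det h}=1-\Theta/180+O(|x|^5)$.

The heat kernel based at $a$ has the expansion
$$H_t(x)\sim(4\pi t)^{-n/2}e^{-|x|^2/4t}\sum_j t^jv_j(x),$$
where
$$v_0=(\det h)^{-1/4},\qquad v_j(x)=v_0(x)\int_0^1\theta^{j-1}(v_0^{-1}\Delta_hv_{j-1})(\theta x)\,d\theta .$$
With $\Delta_0$ the Euclidean Laplacian, this gives
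$$v_0=1+\frac\Theta{360}+O(|x|^5),\qquad v_1=\frac{\Delta_0\Theta}{1080}+O(|x|^3),\qquad v_2=\frac{\Delta_0^2\Theta}{2160}+O(|x|).$$

Define
$$G_+=\int_0^\infty t^{-\gamma-1}e^{-\varepsilon^2/4t}H_t\,dt,\qquad G_-=\int_0^\infty t^{\gamma-1}e^{-\varepsilon^2/4t}\Big(H_t-\frac1{\operatorname{vol}M}\Big)dt .$$
On the eigenspace with eigenvalue $\nu>0$, substitute $t\mapsto\varepsilon^2/(4\nu t)$. This proves the exact identity
$$(-\Delta_h)^{-\gamma}G_+=(4/\varepsilon^2)^\gamma\,G_-. \tag{16}$$

Put $\beta_\pm=\frac n2\pm\gamma$, so that $\beta_+>\beta_->2$. We integrate the heat expansion using
$$\int_0^\infty t^{j-\beta-1}e^{-\ell^2/4t}dt=\Gamma(\beta-j)(4/\ell^2)^{\beta-j}\qquad(j<\beta).$$
For $t\le1$ and $j\ge3$ we bound $t^j$ by $t^{\tau/2}$. The range $t\ge1$, and the remainder of the heat expansion taken to high order, contribute $O(1)$. On $|x|<\delta$ we obtain
$$G_\pm=C_\pm\ell^{-2\beta_\pm}\big(1+\phi_\pm+O(\ell^\tau)\big),$$
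where
$$\phi_\pm=\frac\Theta{360}+\frac{\ell^2\Delta_0\Theta}{4320(\beta_\pm-1)}+\frac{\ell^4\Delta_0^2\Theta}{34560(\beta_\pm-1)(\beta_\pm-2)} .$$
Outside this ball, $G_+=O(1)$.

Let $\tilde f$ be the constant multiple of $\varepsilon^{\beta_+}G_+$ that equals $U_\varepsilon^p(1+\phi_++O(\ell^\tau))$ on the ball. By (16),
$$K\tilde f=c'U_\varepsilon(1+\phi_-+O(\ell^\tau)),$$
with $c'$ independent of $\varepsilon$. By (12) and (14),
$$K(\tilde f-f)=K_0(U_\varepsilon^p\phi_+)+O(\ell^\tau U_\varepsilon).$$
Since $Kf(0)/U_\varepsilon(0)\to1$, we have $c'=1$. Thus
$$Kf=U_\varepsilon(1+\phi_-)-K_0(U_\varepsilon^p\phi_+)+O(\ell^\tau U_\varepsilon).$$

Insert this in $A(f)$, and use $\int U_\varepsilon^pK_0(U_\varepsilon^p\phi_+)=\int U_\varepsilon^{p+1}\phi_+$. With $\varepsilon=1$ in $\phi_\pm$, we get
$$A_4(a)=-\int_{\mathbb R^n}U_1^{p+1}\Big(\frac\Theta{180}+r(\phi_--\phi_+)\Big)dx .$$

The spherical mean of $\Theta$ is a positive multiple of $|x|^4$. Since $\Delta_0$ commutes with spherical means, the means of $\Delta_0\Theta$ and $\Delta_0^2\Theta$ are positive too. As $\beta_+>\beta_->2$, the mean of $\phi_--\phi_+$ is positive. Hence $A_4(a)<0$. ∎

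## 5. Proofs of Theorems 1 and 2

Applying (MP) to $\pm u$ shows that $\ker P=0$. Since $P$ is elliptic and self-adjoint, it is invertible, and by (MP) the kernel of $P^{-1}$ is nonnegative. Thus $K=cP^{-1}$ is admissible.

A positive continuous solution of $u=K(u^p)$ is smooth by elliptic bootstrapping, and it satisfies $Pu=cu^p$. So it suffices to verify (a) or (b) of Proposition 4.

The measure $\mu_f$ is conformally invariant. Indeed, if $\hat h=w^{4/\lambda}h$ and $f=w^p\hat f$, then $\hat K\hat f=w^{-1}Kf$ and $d\hat v=w^{p+1}dv$. Hence $\hat\mu_{\hat f}=\mu_f$.

**The local case.** Suppose that $\lambda>4$ and $W(a)\ne0$ for some $a$, in setting (E) or (I). A conformal factor $e^{2\omega}$, with $\omega$ quadratic near $a$, makes $\mathrm{Ric}(a)=0$. Adding a multiple of $|x|^4$ to $\omega$ also makes $\Delta R(a)=0$. By (15) and Lemma 7,
$$A(f)=S+c_4|W(a)|^2\varepsilon^4+o(\varepsilon^4)<S$$
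for small $\varepsilon$. So (a) holds.

**The remaining cases.** We choose a smooth function $\omega_a(x)$ on $M\times M$ and put $h_a=e^{2\omega_a}h$. Let $f_{a,\varepsilon}$ be the bubble of Section 4 for $h_a$, centred at $a$, multiplied by $e^{(n+2\gamma)\omega_a/2}$.

This family is continuous in $L^q$. By (13) it satisfies (b2), and its measures concentrate at $a$. By Lemma 6, (b1) holds once we find a non-integer $\tau\in(\lambda/2,\lambda)$ such that, for the metric $h_a$,
$$A_j(a)=0\qquad\text{for all }a\in M\text{ and }1\le j<\tau .$$

1. *$\lambda<2$, in any setting.* Take $\omega_a=0$ and $\tau<1$. There is no condition to check.

2. *$\lambda<4$, in setting (E) or (I), or in (H) with vanishing mean curvature.* Take $\omega_a=0$ and $\tau<2$. Then $A_1=0$.

3. *$\lambda=4$, in setting (E) or (I).* Take $\tau=5/2$, and let
$$\omega_a(x)=\frac{R_h(a)\,d(a,x)^2}{4n(n-1)}$$
near the diagonal. Then $h_a$ has zero scalar curvature at $a$, so $A_1(a)=A_2(a)=0$.

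4. *$\lambda>4$ and $W\equiv0$, in setting (E) or (I).* Locally $h=e^{2\varphi}|dx|^2$. With $b=\nabla\varphi(a)$, put
$$\omega_a(x)=\varphi(a)-\varphi(x)-\log\big(1-b\cdot(x-a)+\tfrac14|b|^2|x-a|^2\big).$$
Then $h_a$ is flat near $a$, $\omega_a(a)=0$, and $d\omega_a(a)=0$. Flatness expresses $\nabla^2\omega_a$ in terms of $d\omega_a$, so these properties determine $\omega_a$ near $a$. The local definitions therefore agree near the diagonal, and we extend them by a cutoff. By flatness, $A_j(a)=0$ for all $1\le j<\lambda$.

Cases 1 and 2 prove Theorem 2. Cases 2–4 and the local case prove Theorem 1. ∎

**Remark.** If $M$ is disconnected, use only centres in one component $M_0$ in Section 2. The space $\Sigma_k(M_0)$ is a component of $\Sigma_k(M)$, so $O_k$ extends by zero. We obtain a solution that is positive on a union $M'$ of components and zero elsewhere. Then $K$ vanishes on $M'\times(M\setminus M')$, and we repeat the argument on $M\setminus M'$.

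## 6. Proof of Theorem 3

By Lee's theorem [Le], the spectrum of $-\Delta_{g_+}$ is $[n^2/4,\infty)$, so $P$ is defined. We adapt the scheme of Hang–Yang [HY1] and Li [Li] for the Paneitz operator. Their argument rests on an explicit differential identity, which we replace by the next lemma. The barrier in its proof goes back to [Le, GuQ], and related comparisons appear in [CC, Z].

**Lemma 8.** *If a representative $h$ has $R_h\ge0$, then $Q_h^\gamma\le0$ at every zero of $R_h$.*

**Proof.** Put $J=R_h/(2(n-1))$. Let $z>0$ be Lee's solution of $\Delta_{g_+}z=(n+1)z$ with $\rho z\to1$. It has the expansion [Le, GZ]
$$z=\rho^{-1}\Big(1+\frac J{2n}\rho^2+O(\rho^{\min\{n,4\}})\Big),$$
which may be differentiated. Bochner's formula gives
$$\Delta_{g_+}(z^2-|\nabla z|^2)=-2|\nabla^2z-zg_+|^2 .$$
The boundary value of $z^2-|\nabla z|^2$ is $2J/n\ge0$, so $|\nabla z|\le z$. Therefore $\varphi=z^{-\lambda/2}$ satisfies
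$$-\Delta_{g_+}\varphi=\tfrac\lambda2\Big(n+1-(\tfrac\lambda2+1)\frac{|\nabla z|^2}{z^2}\Big)\varphi\ge s(n-s)\varphi .$$

Let $v=\rho^{\lambda/2}w$ be the solution that defines $P(1)$. The ratio $y=v/\varphi$ tends to $1$ at $M$, and $\operatorname{div}(\varphi^2\nabla y)\ge0$ where $y>0$. Hence $y\le1$, that is, $w\le(\rho z)^{-\lambda/2}$.

Since $\kappa=-J\rho+\cdots$, equation (10) gives
$$w=1-\frac{\lambda J}{8(\gamma-1)}\rho^2+d_\gamma^{-1}Q_h^\gamma\rho^{2\gamma}+o(\rho^{2\gamma}).$$
At a zero of $J$ we have $(\rho z)^{-\lambda/2}=1+o(\rho^{2\gamma})$. Since $d_\gamma>0$ for $1<\gamma<2$, the lemma follows. ∎

Let $G>0$ be the Green function of the conformal Laplacian $L$, and put
$$H(x,y)=c\,G(x,y)^{\lambda/(n-2)}.$$
Fix $0<\eta<\min\{1,\lambda\}$. Since $L^{-1}$ is a classical pseudodifferential operator, in a chart we have
$$G(x,x-z)=c'|z|_{h(x)}^{2-n}\big(1+e(x,z)\big),\qquad |\partial_x^\alpha\partial_z^\beta e|\le C_{\alpha\beta}|z|^{\eta-|\beta|}.$$
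The same holds for $H$, with $-\lambda$ in place of $2-n$.

By the kernel characterization of pseudodifferential operators [St, Chapter VI], for a suitable $c>0$ the operator $H$ has symbol $|\xi|_h^{-2\gamma}$ modulo $S_{1,0}^{-2\gamma-\eta}$. Consequently
$$PH=\mathrm{Id}-T,\qquad T\in\Psi_{1,0}^{-\eta}(M).$$
The operator $T$ is integration against a kernel that is $O(d^{\eta-n})$ and smooth off the diagonal. In particular $T$ is compact on $C^0(M)$. Off the diagonal, $T(x,y)=-P_xH(x,y)$.

We claim that $T(x,y)\ge0$. Fix $y$, and take smooth $\chi_j\ge0$ converging to $\delta_y$, with supports shrinking to $y$. Put $v_j=L^{-1}\chi_j>0$.

The metric $v_j^{4/(n-2)}h$ has nonnegative scalar curvature, which vanishes outside $\operatorname{supp}\chi_j$. By Lemma 8 and conformal covariance, $P(v_j^{\lambda/(n-2)})\le0$ outside $\operatorname{supp}\chi_j$.

We have $v_j\to G(\cdot,y)$ in $L^1$. Since $\lambda<n-2$, the powers $v_j^{\lambda/(n-2)}$ also converge in $L^1$. Passing to the limit in distributions proves the claim.

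Let $\vartheta$ be the spectral radius of $T$ on $C^0(M)$.

*Suppose $\vartheta<1$.* For smooth $f$, the function $g=\sum_{j\ge0}T^jf$ satisfies $g=f+Tg$, so it is smooth, and $P(Hg)=f$. Thus $P$ is onto, and it is injective by self-adjointness. Its inverse $H\sum T^j$ preserves nonnegativity. So (MP) holds, and Theorem 1 gives the first alternative.

*Suppose $\vartheta\ge1$.* The Krein–Rutman theorem gives a nonzero $g\ge0$ with $Tg=\vartheta g$, and $g$ is smooth. Then $u=Hg$ is smooth and positive, and $Pu=(1-\vartheta)g$. This is the second alternative if $\vartheta=1$, and the third if $\vartheta>1$.

Finally, $\int vPu=\int uPv$ for all smooth positive $u,v$. So the second and third alternatives exclude each other, and each excludes the existence of a metric with $Q^\gamma\ge0$, $Q^\gamma\not\equiv0$. Each also provides a positive $u$ with $\int uPu\le0$. This proves the remaining assertions. ∎
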